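# The smooth dual of a reductive $p$-adic group as an orbifold: derived categories, additive invariants and the Baum–Connes map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brodzki and Plymen showed that the smooth dual of $GL_n(F)$ is a complex manifold which has the periodic cyclic homology of the Hecke algebra and retracts onto the tempered dual. We extend this to every reductive $p$-adic group and lift it to derived categories. The smooth dual is a union of twisted orbifolds $[(\mathbb A^l\times\mathbb G_m^k)/R]$, and the derived category of each Bernstein block has a semiorthogonal decomposition into their derived categories. It follows that the inclusion of the Hecke algebra in the asymptotic Hecke algebra induces an isomorphism on every additive invariant, including algebraic K-theory and Hochschild homology. We deduce an integral geometric counterpart of the Baum–Connes map.

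## 1. Introduction

Let $G$ be a connected reductive group over a non-archimedean local field $F$ of any characteristic. Let $\mathcal H(G)\subset\mathcal S(G)\subset C_r^*(G)$ be its Hecke, Schwartz and reduced $C^*$-algebras.

### 1.1. Previous results

For $G=GL_n(F)$, Brodzki and Plymen [BP] showed that the smooth dual $\Pi(G)$ is a disjoint union of varieties $\mathbb A^l\times\mathbb G_m^k$ whose cohomology is $HP_*(\mathcal H(G))$. They also showed that $\Pi(G)$ deformation retracts onto the tempered dual. Their main result, Theorem 4.1, says that this retraction corresponds under Chern characters to the Baum–Connes map.

The strongest related results known to me are the following.

* Lafforgue [La] proved that the Baum–Connes map $\mu$ is bijective for all $G$.
* Solleveld proved $HP_*(\mathcal H(G))\cong HP_*(\mathcal S(G))$ for all $G$ [So1]. He constructed a bijection between the smooth dual and a union of twisted extended quotients [So2], and computed $HH_*(\mathcal H(G))$ [So3] and $K_*(C_r^*(G))$ [So4].
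* Clare and Crisp [CC] showed that the Plancherel summands of $C_r^*(G)$ are Morita equivalent to twisted crossed products.
* Bartels and Lück [BL] expressed the algebraic K-theory of $\mathcal H(G)$ as an equivariant homology of the building.
* Braverman and Kazhdan [BK] defined the asymptotic Hecke algebra $\mathcal J(G)$, with $\mathcal H(G)\subset\mathcal J(G)\subset\mathcal S(G)$. In characteristic zero, Suzuki [Su] classified its simple modules and proved that $\mathcal H(G)\to\mathcal J(G)$ is an isomorphism on $HH_0$, extending the Iwahori case in [BDD]. He raised the question of higher Hochschild homology. Dawydiak [Da] showed that the Hochschild homologies agree for inner forms of $GL_n$.

### 1.2. Statement of results

Fix a Bernstein component $\mathfrak s$. Fix a compact open subgroup $K$ so small that every irreducible representation in $\mathfrak s$ has a nonzero $K$-fixed vector. Let
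$$H\subset J\subset S\subset C_r$$
be the $K$-biinvariant parts of the $\mathfrak s$-summands of $\mathcal H(G)$, $\mathcal J(G)$, $\mathcal S(G)$ and $C_r^*(G)$. The Bernstein block $\mathrm{Rep}(G)^{\mathfrak s}$ is the category of $H$-modules.

Consider pairs $(M,\delta)$, where $\delta$ is a discrete series representation of a Levi subgroup $M$ and its parabolic induction lies in $\mathfrak s$. Let $\Delta$ be the finite set of their classes $d=[M,\delta]$ modulo conjugation and unramified twist. Then $J=\prod_{d\in\Delta}J_d$. Let $a(d)$ be the squared length of the real part of the cuspidal support of $\delta$. Number $\Delta=\{d_1,\dots,d_b\}$ so that $a(d_1)\le\dots\le a(d_b)$.

A *twisted orbifold* $[Y/R]_\natural$ consists of a smooth affine variety $Y$, a finite group $R$ acting on it, and a 2-cocycle $\natural$ of $R$ with values in roots of unity. Its *coherent sheaves* are the finitely generated modules over $\mathcal O(Y)\rtimes_\natural R$. Its *points* are the simple modules. They correspond to $R$-orbits of pairs $(y,\rho)$ with $y\in Y$ and $\rho$ a simple $\mathbb C[R_y,\natural]$-module.

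**Theorem A.** *For each $d\in\Delta$ there is a twisted orbifold $\Pi_d=[Y_d/R_d]_{\natural_d}$, with $Y_d\cong\mathbb A^l\times\mathbb G_m^k$, such that $J_d$ is Morita equivalent to $\mathcal O(Y_d)\rtimes_{\natural_d}R_d$. The points of $\Pi^{\mathfrak s}=\bigsqcup_d\Pi_d$ correspond bijectively to the irreducible representations in $\mathfrak s$. The tempered ones are the points over a compact subset $Y_d^t\subset Y_d$, which is an $R_d$-equivariant strong deformation retract of $Y_d$.*

**Theorem B.** *Restriction along $H\to J_d$ gives fully faithful functors from $D^b\mathrm{Coh}(\Pi_d)$ to the bounded derived category of finitely generated representations in $\mathfrak s$. These functors send points to standard modules and give a semiorthogonal decomposition*
$$D^b\big(\mathrm{Rep}_{fg}(G)^{\mathfrak s}\big)=\big\langle D^b\mathrm{Coh}(\Pi_{d_b}),\dots,D^b\mathrm{Coh}(\Pi_{d_1})\big\rangle .$$
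*That is, the pieces generate, and there are no nonzero morphisms from the piece $d_i$ to the piece $d_j$ when $i<j$.*

An *additive invariant* is a functor from small $\mathbb C$-linear dg categories to an additive category that inverts Morita equivalences and turns semiorthogonal decompositions into direct sums [Ta]. Examples are algebraic K-theory, $HH$, $HC$, $HP$, and Blanc's topological K-theory $K^{Bl}$ [Bl]. We evaluate such invariants on algebras and orbifolds through their perfect complexes.

**Theorem C.** *For every additive invariant $\Phi$, the inclusion $H\subset J$ induces an isomorphism*
$$\Phi(H)\xrightarrow{\ \sim\ }\Phi(J)\cong\bigoplus_{d\in\Delta}\Phi(\Pi_d).$$
*In particular, $\mathcal H(G)\to\mathcal J(G)$ is an isomorphism on algebraic K-theory and on Hochschild homology in all degrees.*

Write $K^*(\Pi(G))$ and $K^*(\Pi^t(G))$ for the direct sums, over all $\mathfrak s$ and $d$, of the twisted equivariant topological K-groups $K^*_{R_d,\natural_d}(Y_d)$ and $K^*_{R_d,\natural_d}(Y^t_d)$.

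**Theorem D.** (a) *There are isomorphisms of $\mathbb Z/2$-graded abelian groups*
$$K^{Bl}_*(\mathcal H(G))\xrightarrow{\sim}K^*(\Pi(G))\xrightarrow{\sim}K^*(\Pi^t(G))\xrightarrow{\sim}K_*(C_r^*(G))\xleftarrow[\mu]{\sim}K_*^{top}(G).$$
*The second is inverse to pullback along the retraction. On projective modules, the composite of the first three is extension of scalars from $\mathcal H(G)$ to $C_r^*(G)$.*

(b) *The inclusion $H\subset S$ factors as $H\to J\to J^\infty\to S$, where $J^\infty$ is the smooth version of $J$ defined in §7. The last map is a smooth homotopy equivalence whose inverse is induced by the retraction. All three maps are isomorphisms on $HP_*$.*

Theorems B and C are the main new results. Together with Theorems A and D they strengthen [BP] in three ways: the group is arbitrary, periodic cyclic homology is replaced by the derived category and all its additive invariants, and the K-theoretic statement is integral. The proofs use neither types nor the local Langlands correspondence. The bijectivity of $\mu$ is Lafforgue's theorem and is not reproved.

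Several ideas come from earlier work. Ordering by the length of the cuspidal support is used in [So1], and formal completion of $S$ in [OS1]. Section 3 refines Suzuki's local description of $J$. Section 4 is an algebraic analogue of the construction in [CC].

## 2. Preliminaries

### 2.1. Notation and standard facts

Fix a minimal Levi subgroup $M_0$ with Weyl group $W$, and a special maximal compact subgroup $K_{\max}$ in good position. We take $K$ normal in $K_{\max}$; shrinking $K$ does not change the Morita classes of our algebras. All Levi and parabolic subgroups contain $M_0$. The functors $I_P$ and $r_P$ are normalized induction and Jacquet restriction.

Identify $\mathfrak a_M^*=X^*(M)\otimes\mathbb R\subset\mathfrak a_{M_0}^*$ with the group of positive unramified characters of $M$. Fix a $W$-invariant inner product on $\mathfrak a_{M_0}^*$. For an irreducible representation $\sigma$ of $M$, the absolute value of its central character defines $\mathrm{Re}\,\sigma\in\mathfrak a_M^*$. An unramified character $\chi$ is *$P$-dominant* if $(\mathrm{Re}\,\chi,\alpha)\ge0$ for all roots $\alpha$ in the unipotent radical of $P$.

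We use the following facts from [Be], [Re] and [Wa].

**(F1)** The algebra $H$ has finite global dimension. It is finite over its centre $Z$, the ring of regular functions on the variety of cuspidal supports in $\mathfrak s$. The functor $I_Q$ is left adjoint to $r_{\bar Q}$. The composites $r_{\bar Q}I_{Q'}$ are described by the geometric lemma.

**(F2)** If $\tau$ is tempered and $\sigma$ is a constituent of $r_P\tau$, then $\mathrm{Re}\,\sigma$ is a non-negative combination of roots in the unipotent radical of $P$. Every irreducible tempered representation is a summand of some $I_P(\delta)$ with $\delta$ discrete series. The pair $(M,\delta)$, its *discrete support*, is unique up to conjugacy.

**(F3)** A *Langlands triple* $(Q,\tau,\nu)$ consists of a parabolic $Q$ with Levi factor $L$, an irreducible tempered representation $\tau$ of $L$, and a strictly $Q$-dominant $\nu\in\mathfrak a_L^*$. The *standard module* $I_Q(\tau\nu)$ has a unique irreducible quotient. This gives a bijection from conjugacy classes of triples to $\mathrm{Irr}(G)$.

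Fix $d=[M,\delta]$. Let $X$ be the complex torus of unramified characters of $M$, and $X^u$ its unitary subgroup. For $P$ with Levi factor $M$, realize all the spaces $I_P(\delta\chi)^K$ on one finite-dimensional space $V_P$ by restricting functions to $K_{\max}$.

**(F4)** [Wa, IV] The intertwining operators $A_{P'|P}(\chi):V_P\to V_{P'}$ are rational in $\chi$ and generically invertible. They are compatible with conjugation and with induction in stages. The product $A_{P''|P'}A_{P'|P}$ is a rational scalar multiple of $A_{P''|P}$. For unitary $\chi$, the operators $A_{P'|P}(\chi)$ and $A_{P|P'}(\chi)$ are adjoint.

If $P,P'$ are adjacent across the reduced root $\alpha$, then $A_{P'|P}$ is induced from the corresponding Levi subgroup $M_\alpha$. It therefore depends only on $z_\alpha(\chi)$, where $z_\alpha:X\to\mathbb C^\times$ is the quotient by the unramified characters of $M_\alpha$. We normalize so that $|z_\alpha(\chi)|>1$ exactly when $(\mathrm{Re}\,\chi,\alpha)>0$. Thus $z_{-\alpha}=z_\alpha^{-1}$.

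### 2.2. The algebra $J_d$

Consider the algebra of families $f=(f_P)_P$, with $f_P\in\mathbb C(X)\otimes\mathrm{End}(V_P)$, that satisfy $f_{P'}A_{P'|P}=A_{P'|P}f_P$. By (F4), any one component $f_P$ can be chosen freely and determines the others.

**Lemma 2.1.** *There is a sheaf $\mathcal E$ of such families on $X$ which is Zariski locally a matrix algebra over $\mathcal O_X$ and satisfies*
$$\mathcal E_\chi=\{f: f_P\text{ is regular at }\chi\}\quad\text{whenever $\chi$ is $P$-dominant.}$$

*Proof.* Let $P,P'$ be adjacent across $\alpha$. Multiply $A_{P'|P}$ by a rational function of $z=z_\alpha$ to get a polynomial matrix $B(z)$ whose entries have no common zero. On $|z|=1$ the matrix $B(z)^*B(z)$ is scalar, by (F4) and continuity, and it is nonzero. So $B(z)$ is invertible there.

Hence there are finite sets $\Sigma_\alpha\subset\mathbb C^\times$, disjoint from the unit circle and with $\Sigma_{-\alpha}=\Sigma_\alpha^{-1}$, with the following property. If $P,P'$ are adjacent across $\alpha$ and $z_\alpha(\chi)\notin\Sigma_\alpha$, then $f_P$ is regular at $\chi$ if and only if $f_{P'}$ is.

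Let $U_P$ be the set of $\chi$ such that $z_\alpha(\chi)\notin\Sigma_\alpha\cap\{|z|<1\}$ for every reduced root $\alpha$ of $P$. It is Zariski open and contains all $P$-dominant characters, so the $U_P$ cover $X$. On $U_P\cap U_{P'}$ we have $z_\alpha\notin\Sigma_\alpha$ for every $\alpha$ separating $P$ from $P'$. A minimal gallery from $P$ to $P'$ crosses only these walls. So the sheaves $\mathcal O_{U_P}\otimes\mathrm{End}(V_P)$ agree on overlaps and glue. ∎

Let
$$\Gamma=\{(w,\psi)\in (N_G(M)/M)\times X: w\delta\cong\delta\psi\}.$$
Every such $\psi$ is unitary. This finite group acts faithfully on $X$ by $(w,\psi)\chi=\psi\cdot w\chi$. The pairs $(M,\delta\chi)$ and $(M,\delta\chi')$ are conjugate exactly when $\chi'\in\Gamma\chi$.

For $\gamma=(w,\psi)$, translation by a representative of $w$ in $K_{\max}$, followed by an isomorphism $w\delta\cong\delta\psi$, gives $t_\gamma:I_P(\delta\chi)\to I_{wP}(\delta\cdot\gamma\chi)$. This operator is independent of $\chi$ and unique up to a scalar. The formula
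$$(\gamma f)_{wP}(\gamma\chi)=t_\gamma f_P(\chi)t_\gamma^{-1}$$
makes $\mathcal E$ a $\Gamma$-equivariant sheaf of algebras. Put
$$J_d=\mathcal E(X)^\Gamma .$$
This is the $d$-summand of the Braverman–Kazhdan algebra (see [Su, §4.1]), and we take it as the definition. The map $H\to J_d$ is $h\mapsto(I_P(\delta\chi)(h))_P$.

Let $(M_c,\sigma)$ be the cuspidal support of $\delta$, so that $a(d)=|\mathrm{Re}\,\sigma|^2$. The centre $Z$ acts on $I_P(\delta\chi)$ through the point $(M_c,\sigma\chi)$. The resulting morphism $X\to\mathrm{Spec}\,Z$ is finite, so **$J_d$ is a finite $Z$-module**. Since $\delta$ has unitary central character, $\mathrm{Re}\,\sigma$ is orthogonal to $\mathfrak a_M^*$. Therefore
$$|\mathrm{Re}(\sigma\chi)|^2=a(d)+|\mathrm{Re}\,\chi|^2. \tag{1}$$

### 2.3. Three theorems from harmonic analysis

Write $\mathcal E(\chi)$ for the fibre of $\mathcal E$ at $\chi$.

**(F5) The Plancherel theorem** [Wa], [Pl]. Fourier transform gives
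$$S\cong\prod_{d\in\Delta}C^\infty(X^u,\mathcal E)^\Gamma,\qquad C_r\cong\prod_{d\in\Delta}C(X^u,\mathcal E)^\Gamma,$$
where $X$, $\mathcal E$ and $\Gamma$ depend on $d$.

**(F6) The Knapp–Stein theorem** [Si]. Let $u\in X^u$, and let $N_u\subset\Gamma_u$ be the subgroup acting trivially on $\mathcal E(u)$. Then $N_u$ is generated by elements acting on $\mathfrak a_M^*$ as reflections. For each element of the R-group $\Gamma_u/N_u$, choose a unit of $\mathcal E(u)$ implementing its action. These units, which are normalized intertwining operators up to scalars, are linearly independent.

**(F7) The comparison theorem** of Meyer and Schneider–Zink ([Me]; see [OS2] for this form). For admissible tempered $\pi,\pi'$ in $\mathfrak s$, the natural map
$$\mathrm{Ext}^*_S(\pi^K,\pi'^K)\to\mathrm{Ext}^*_H(\pi^K,\pi'^K)$$
is bijective. Here $S$ is regarded as an abstract algebra.

We also apply (F1)–(F7) to Levi subgroups of $G$.

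## 3. The local structure of $J_d$

Let $\widehat{\mathcal E}_\chi$ be the completed stalk at $\chi$. The completion of $J_d$ at the point $\Gamma\chi\in X/\Gamma$ is
$$\widehat J_\chi=(\widehat{\mathcal E}_\chi)^{\Gamma_\chi}.$$

Write $\chi=u\nu$ with $u$ unitary and $\nu\in\mathfrak a_M^*$. Let $Q$ be the parabolic subgroup defined by the roots $\alpha$ with $(\alpha,\nu)\ge0$, and let $L\supset M$ be its Levi factor. Then $\nu\in\mathfrak a_L^*$ is strictly $Q$-dominant. Choose $P\subset Q$ with Levi factor $M$, so that $\chi$ is $P$-dominant.

Let $K_L$ be the image of $K\cap Q$ in $L$, and let $m=|Q\backslash G/K|$. Since $K$ is normal in $K_{\max}$, evaluation at representatives in $K_{\max}$ gives a natural isomorphism of vector spaces
$$I_Q(\pi\nu)^K\cong(\pi^{K_L})^m . \tag{2}$$
Let $\mathfrak s_L$ be the Bernstein component of $I^L_{P\cap L}(\delta)$. By (2), every irreducible representation in $\mathfrak s_L$ has a nonzero $K_L$-fixed vector. We mark the objects attached to $(L,\mathfrak s_L,K_L)$ and $(M,\delta)$ with a superscript $L$.

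**Lemma 3.1.** *We have $\Gamma_\chi=\Gamma^L_u$, and there is an equivariant isomorphism $\widehat{\mathcal E}_\chi\cong M_m(\widehat{\mathcal E}^L_u)$. There is a homomorphism $\theta$ making the square*
$$\begin{array}{ccc}H&\xrightarrow{\ \theta\ }&M_m(H^L)\\ \downarrow&&\downarrow\\ \widehat J_\chi&\xrightarrow{\ \sim\ }&M_m(\widehat J^L_u)\end{array}$$
*commute, such that the functor $\pi\mapsto I_Q(\pi\nu)$ corresponds to $E\mapsto\theta^*(E^m)$.*

*Proof.* An element $(w,\psi)$ fixes $u\nu$ if and only if it fixes $u$ and $w\nu=\nu$. The last condition says that $w\in N_L(M)/M$. Thus $\Gamma_\chi=\Gamma_u^L$.

By (2), $H$ acts by natural endomorphisms on the functor $E\mapsto E^m$ from $H^L$-modules to vector spaces. By Yoneda's lemma these endomorphisms form $M_m(H^L)$. This defines $\theta$.

Apply (2) to the family $\pi=I^L_{P\cap L}(\delta\chi')$. It gives $V_P=(V^L_{P\cap L})^m$, independently of $\chi'$. By Lemma 2.1,
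$$\widehat{\mathcal E}_\chi=\widehat{\mathcal O}_\chi\otimes\mathrm{End}(V_P),\qquad \widehat{\mathcal E}^L_u=\widehat{\mathcal O}_u\otimes\mathrm{End}(V^L_{P\cap L}).$$
Translation by $\nu$ now gives the isomorphism, and it is compatible with $\theta$ by construction.

An element $\gamma=(w,\psi)\in\Gamma_\chi$ acts through conjugation by $A_{P|wP}\,t_\gamma$. Both $P$ and $wP$ lie in $Q$. By (F4), this operator is induced, up to a scalar, from the corresponding operator for $L$. This proves equivariance. ∎

The next statement is Suzuki's classification. We include the short proof.

**Lemma 3.2.** *The simple $J_d$-modules over $\Gamma\chi$ restrict to the $H$-modules $I_Q(\tau\nu)^K$, one for each isomorphism class of irreducible summands $\tau$ of $I^L_{P\cap L}(\delta u)$. Thus the simple $J$-modules correspond bijectively to the conjugacy classes of Langlands triples in $\mathfrak s$.*

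*Proof.* Evaluation $\widehat J^L_u\to\mathcal E^L(u)^{\Gamma_u^L}$ is onto, by averaging. Its kernel lies in the Jacobson radical, because an invariant section with value $1$ at $u$ has an invariant inverse in the completed stalk.

By (F5) and the density of $H^L$ in $S^L$, the target is the image of $H^L$ in $\mathrm{End}(I^L_{P\cap L}(\delta u)^{K_L})$. So the simple $\widehat J^L_u$-modules are the $\tau^{K_L}$. Now apply Lemma 3.1. The last assertion follows from the existence and uniqueness of discrete supports. ∎

## 4. Proof of Theorem A

Put $V=\mathfrak a_M^*$. Write $X=V_{\mathbb C}/\Lambda$ with $X^u=V/\Lambda$, where $\Lambda\subset V$ is a lattice. The lifts of elements of $\Gamma$ form a discrete group $\widetilde\Gamma$ of affine isometries of $V$, with $\widetilde\Gamma/\Lambda=\Gamma$. Pull $\mathcal E$ back to $V_{\mathbb C}$. For $x\in V_{\mathbb C}$, let $N_x\subset\widetilde\Gamma_x$ be the subgroup acting trivially on the fibre at $x$.

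**Step 1: a reflection group.** The fixed locus of $\gamma\in\widetilde\Gamma_x$ is an affine subspace. Along it, $\gamma$ acts on the bundle $\mathcal E$ with finite order, so the dimension of the invariants in a fibre is constant. Hence, if $\gamma$ acts trivially on one fibre over its fixed locus, it acts trivially on all of them.

Let $W_a$ be generated by the reflections lying in the groups $N_y$ with $y\in V$. This set of reflections is stable under conjugation, so $W_a$ is normal in $\widetilde\Gamma$. We claim that
$$(W_a)_x=N_x\quad\text{for all }x=y+iv\in V_{\mathbb C}. \tag{3}$$

The observation above and (F6) give $N_x\subset N_y\subset W_a$. Conversely, an element of $(W_a)_x$ fixes $y$ and $y+v$. By [Bo, V, §3.3] it is a product of generating reflections that fix both points. These reflections fix $x$, and they lie in $N_x$ by the same observation. This proves (3).

**Step 2: the variety.** Write $V=V_1\oplus V_0$, where $V_1$ is spanned by the normals to the mirrors of $W_a$ and $V_0=V_1^\perp$. The set of mirrors is $\Lambda$-stable, so each mirror has a distinct parallel mirror. Hence the translations in $W_a$ span $V_1$.

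Move the origin to a special point. By [Bo, VI, §2.5], $W_a=\Lambda_1\rtimes W_1$ is the affine Weyl group of a root system on $V_1$, with coroot lattice $\Lambda_1$. The group $\Lambda_0=\Lambda\cap V_0$ is a lattice in $V_0=V^{W_1}$ and is normal in $\widetilde\Gamma$. Put
$$T=V_{0,\mathbb C}/\Lambda_0,\qquad Y=V_{\mathbb C}/W_a\Lambda_0,\qquad R=\widetilde\Gamma/W_a\Lambda_0 .$$
The group $R$ is finite. By the theorem on exponential invariants [Bo, VI, §3.4],
$$Y=\big((V_{1,\mathbb C}/\Lambda_1)/W_1\big)\times T\cong\mathbb A^l\times\mathbb G_m^k .$$

Let $Y^t$ be the image of $V$. It is the product of a closed alcove and a compact torus. The homotopy $y+iv\mapsto y+itv$ commutes with $\widetilde\Gamma$. It descends to an $R$-equivariant strong deformation retraction of $Y$ onto $Y^t$.

**Step 3: descent.** The torus $X'=V_{\mathbb C}/((\Lambda\cap\Lambda_1)\oplus\Lambda_0)$ is a finite cover of $X$. The variety $Y$ is its quotient by the finite group $W_a/(\Lambda\cap\Lambda_1)$. By (3), the stabilizers in this group act trivially on the fibres of the pullback of $\mathcal E$.

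Kempf's descent lemma [DN, Théorème 2.3] says that an equivariant vector bundle with this property descends to the quotient. We obtain an $R$-equivariant Azumaya algebra $\mathcal B$ on $Y$, with
$$J_d=\mathcal B(Y)^R,\qquad C(X^u,\mathcal E)^\Gamma=C(Y^t,\mathcal B)^R. \tag{4}$$

**Step 4: the cocycle.** The subvariety $\{0\}\times T\subset X'$ maps isomorphically onto a subvariety $\{\mathrm{pt}\}\times T\subset Y$. There $\mathcal B$ is Zariski locally a matrix algebra, by Lemma 2.1. Now $\mathrm{Br}(T)$ injects into $\mathrm{Br}(\mathbb C(T))$, and $\mathrm{Br}(\mathbb A^l\times T)=\mathrm{Br}(T)$ [AG, §7]. Hence $\mathcal B=\mathcal End(\mathcal V)$ for a vector bundle $\mathcal V$, say of rank $n$.

Since $\mathrm{Pic}(Y)=0$, the action of each element of $R$ on $\mathcal B$ lifts to $\mathcal V$, uniquely up to $\mathcal O(Y)^\times$. Also $\det\mathcal V$ has a generator $\omega$, which each lift multiplies by a unit. Every unit is a constant times a character of $T$.

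Replace $\Lambda_0$ by $n\Lambda_0$. Change $Y$ and $R$ accordingly, and pull back $\mathcal B$, $\mathcal V$ and $\omega$. All the preceding statements remain true, and the units just considered become $n$-th powers. So every element of $R$ now has a lift fixing $\omega$. These lifts form a central extension
$$1\to\mu_n\to R^+\to R\to1$$
acting on $\mathcal V$. Let $D=\mathcal O(Y)\rtimes_\natural R$ be the factor of $\mathcal O(Y)\rtimes R^+$ on which $\mu_n$ acts as it does on $\mathcal V^\vee$.

**Step 5: Morita equivalence.** The $D$-module $\mathcal V^\vee$ is finitely generated and projective. By (4), $\mathrm{End}_D(\mathcal V^\vee)^{op}=J_d$. It is a generator provided it maps nontrivially to every simple module $(y,\rho)$. This holds when every simple $\mathbb C[R_y,\natural]$-module occurs in the fibre $\mathcal V^\vee(y)$.

Let $x\in V_{\mathbb C}$ lie over $y\in Y$. By (3), $R_y=\widetilde\Gamma_x/N_x$. By Lemma 3.1 and (F6) for $L$, the elements of $R_y$ act on $\mathcal V(y)$ by linearly independent operators. So the semisimple algebra $\mathbb C[R_y,\natural]$ acts faithfully on $\mathcal V^\vee(y)$, and every simple module occurs. Thus $J_d$ is Morita equivalent to $D$.

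Lemma 3.2 and (F3) give the bijection on points. A Langlands quotient is tempered exactly when $\nu=0$, that is, when $y\in Y^t$. ∎

In particular, $J_d$ has finite global dimension.

## 5. Extensions between standard modules

**Lemma 5.1.** (a) *If $u\in X^u$ and $E,E'$ are simple $\widehat J_u$-modules, then restriction $\mathrm{Ext}^*_{\widehat J_u}(E,E')\to\mathrm{Ext}^*_H(E,E')$ is bijective.*

(b) *If $\tau,\tau'$ are irreducible tempered and $\mathrm{Ext}^*_G(\tau,\tau')\ne0$, then their discrete supports are conjugate.*

*Proof.* (a) By (F5), Borel's lemma and averaging, Taylor expansion at $u$ is a surjection $S\to\widehat J_u$. Its kernel $\mathfrak f$ consists of the elements whose $d$-component vanishes to infinite order along $\Gamma u$.

Choose a smooth $\Gamma$-invariant function on $X^u$ which is positive off $\Gamma u$ and equals the squared distance to $\Gamma u$ near that orbit. Extend it by $1$ on the other factors of $S$. This gives a central element $c\in S$ which acts bijectively on $\mathfrak f$ and by zero on $E$. It therefore acts both bijectively and by zero on $\mathrm{Tor}^S_i(\mathfrak f,E)$, so these groups vanish for all $i\ge0$.

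It follows that $\widehat J_u\otimes^{\mathbf L}_SE=E$. By adjunction, restriction $\mathrm{Ext}^*_{\widehat J_u}(E,E')\to\mathrm{Ext}^*_S(E,E')$ is bijective. Now apply (F7).

(b) The two representations lie in one Bernstein block. By (F5), the centre of $S$ separates non-conjugate discrete supports. Apply (F7). ∎

For a finite length representation $\pi$ of $L$, let $\pi_{[\nu]}$ be the direct summand whose constituents have real part $\nu$. The functor $\pi\mapsto\pi_{[\nu]}$ is exact. For a Langlands triple $(Q,\tau,\nu)$ and a finite length representation $\pi$ of $G$, second adjointness gives
$$\mathrm{Ext}^*_G(I_Q(\tau\nu),\pi)=\mathrm{Ext}^*_L\big(\tau\nu,(r_{\bar Q}\pi)_{[\nu]}\big). \tag{5}$$

The next lemma is the usual estimate behind the Langlands classification.

**Lemma 5.2.** *Let $(Q,\tau,\nu)$ and $(Q',\tau',\nu')$ be Langlands triples with $|\nu'|\le|\nu|$. Then $(r_{\bar Q}I_{Q'}(\tau'\nu'))_{[\nu]}=0$ unless $(Q',\nu')$ is $W$-conjugate to $(Q,\nu)$. If $(Q',\nu')=(Q,\nu)$, the unit of adjunction is an isomorphism*
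$$\tau'\nu\xrightarrow{\sim}(r_{\bar Q}I_Q(\tau'\nu))_{[\nu]}.$$

*Proof.* The geometric lemma filters $r_{\bar Q}I_{Q'}(\tau'\nu')$ with subquotients
$$I^L_{L\cap wQ'}\ r^{wL'}_{\bar Q\cap wL'}\big(w(\tau'\nu')\big),\qquad w\in W_L\backslash W/W_{L'}.$$
By (F2), the real part of a constituent is the orthogonal projection to $\mathfrak a_L^*$ of a vector $w\nu'+\lambda$. Here $\lambda$ is a non-negative combination of roots in the unipotent radical of $\bar Q$, so $(\lambda,\nu)\le0$.

If this projection equals $\nu$, then $|\nu|^2\le(w\nu',\nu)$. Hence
$$|w\nu'-\nu|^2\le|\nu'|^2-|\nu|^2\le0 .$$
So $w\nu'=\nu$, and therefore $wQ'=Q$.

If $(Q',\nu')=(Q,\nu)$, this forces $w\in W_L$, and the corresponding subquotient is $\tau'\nu$. The unit is nonzero because $I_Q(\tau'\nu)\ne0$. It is therefore an isomorphism onto this irreducible summand. ∎

**Corollary 5.3.** *Every irreducible representation in $\mathfrak s$ lies in the triangulated category generated by the standard modules in $\mathfrak s$.*

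*Proof.* Let $\pi$ be a composition factor of $I_Q(\tau\nu)$ whose Langlands triple $(Q',\tau',\nu')$ has $|\nu'|\ge|\nu|$. By (5), $(r_{\bar Q'}\pi)_{[\nu']}\neq0$. Lemma 5.2, with the roles exchanged, lets us assume $(Q',\nu')=(Q,\nu)$. Since $(r_{\bar Q}I_Q(\tau\nu))_{[\nu]}$ is irreducible, only one composition factor has this property, counted with multiplicity. It is the Langlands quotient.

So all the other factors have $|\nu'|<|\nu|$. There are finitely many irreducible representations with a given cuspidal support, and induction on $|\nu|$ finishes the proof. ∎

**Proposition 5.4.** *Let $E$ be a simple $J_d$-module and $E'$ a simple $J_{d'}$-module, with $a(d')\ge a(d)$.*

(a) *If $d\ne d'$, then $\mathrm{Ext}^*_H(E,E')=0$.*

(b) *If $d=d'$, then restriction $\mathrm{Ext}^*_{J_d}(E,E')\to\mathrm{Ext}^*_H(E,E')$ is bijective.*

*Proof.* Let $E,E'$ lie over the orbits of $\chi,\chi'$. Let $(Q,\tau,\nu)$ and $(Q',\tau',\nu')$ be their triples from Lemma 3.2.

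Suppose $\mathrm{Ext}^*_H(E,E')\ne0$. Then $Z$ acts on both modules by the same character. By (1), $a(d)+|\nu|^2=a(d')+|\nu'|^2$, so $|\nu'|\le|\nu|$. By (5) and Lemma 5.2, after conjugation we have $(Q',\nu')=(Q,\nu)$ and $\mathrm{Ext}_L^*(\tau,\tau')\ne0$. Lemma 5.1(b) for $L$ then shows that $(M,\delta\chi)$ and $(M',\delta'\chi')$ are conjugate. Thus $d=d'$ and $\Gamma\chi=\Gamma\chi'$.

This proves (a). It also proves (b) when the orbits differ, since the centre of $J_d$ then separates $E$ from $E'$ and both sides vanish.

Now let $d=d'$ and $\chi=\chi'$. Lemma 3.1 gives a commutative square
$$\begin{array}{ccc}\mathrm{Ext}^*_{\widehat J^L_u}(\tau^{K_L},\tau'^{K_L})&\longrightarrow&\mathrm{Ext}^*_{\widehat J_\chi}(E,E')\\ \downarrow&&\downarrow\\ \mathrm{Ext}^*_L(\tau,\tau')&\xrightarrow{\ I_Q(-\otimes\nu)\ }&\mathrm{Ext}^*_H(E,E').\end{array}$$
The top arrow is bijective by Morita equivalence. The left arrow is bijective by Lemma 5.1(a) for $L$. Under (5), the bottom arrow is induced by the unit of adjunction, so it is bijective by Lemma 5.2. Hence the right arrow is bijective.

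Finally, $\widehat J_\chi$ is flat over $J_d$ and $\widehat J_\chi\otimes_{J_d}E=E$. So restriction identifies $\mathrm{Ext}^*_{\widehat J_\chi}(E,E')$ with $\mathrm{Ext}^*_{J_d}(E,E')$. ∎

## 6. Proofs of Theorems B and C

Write $J_i=J_{d_i}$.

**Proposition 6.1.** *Multiplication $J_i\otimes^{\mathbf L}_HJ_i\to J_i$ is a quasi-isomorphism, and $J_j\otimes^{\mathbf L}_HJ_i=0$ for $j>i$.*

*Proof.* For $j>i$ let $\Xi=J_j\otimes^{\mathbf L}_HJ_i$. For $j=i$ let $\Xi$ be the cone of the multiplication map. In both cases $\Xi$ is a complex of $(J_j,J_i)$-bimodules whose cohomology is bounded and finite over $Z$. By adjunction, Proposition 5.4 says that
$$\mathrm{RHom}_{J_j}(\Xi\otimes^{\mathbf L}_{J_i}E,\,E')=0 \tag{6}$$
for all simple modules $E$ over $J_i$ and $E'$ over $J_j$.

Suppose $\Xi\ne0$, and let $N$ be its highest nonzero cohomology. By Nakayama's lemma, $N/\mathfrak mN\ne0$ for some maximal ideal $\mathfrak m\subset Z$. This finite-dimensional bimodule has a simple quotient, which has the form $E'\otimes E^*$ with $E,E'$ simple. Then $\mathrm{Hom}_{J_j}(N\otimes_{J_i}E,E')\ne0$. But this group is the lowest cohomology of the complex in (6), a contradiction. ∎

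*Proof of Theorem B.* The algebras $H$ and $J_i$ are finite over $Z$ and have finite global dimension. So their bounded derived categories of finitely generated modules are their categories of perfect complexes. Restriction and its left adjoint $J_i\otimes^{\mathbf L}_H-$ preserve these categories.

By the first part of Proposition 6.1, the counit of this adjunction is an isomorphism. So restriction is fully faithful. By the second part, there are no nonzero morphisms from the $i$-th piece to the $j$-th when $i<j$.

To prove generation, take $N\in D^b(H\text{-mod})$. Put $N_b=N$, and define $N_{i-1}$ by the triangle
$$N_{i-1}\to N_i\to J_i\otimes^{\mathbf L}_HN_i\to .$$
Proposition 6.1 and descending induction give $J_j\otimes^{\mathbf L}_HN_{i-1}=0$ for all $j\ge i$. Thus $J\otimes_H^{\mathbf L}N_0=0$.

By Lemma 3.2, $\mathrm{RHom}_H(N_0,E)=0$ for every standard module $E$. By Corollary 5.3, the same holds for every simple $H$-module. If $N_0$ were nonzero, its highest cohomology would have a simple quotient, which is impossible. So $N_0=0$, and $N$ lies in the category generated by the pieces.

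Theorem A identifies the $i$-th piece with $D^b\mathrm{Coh}(\Pi_{d_i})$. Lemma 3.2 shows that points go to standard modules. ∎

*Proof of Theorem C.* Functors given by perfect bimodules act on any additive invariant, with composition given by the derived tensor product [Ta]. By Theorem B, restriction induces an isomorphism $\alpha:\bigoplus_i\Phi(J_i)\to\Phi(H)$.

Let $\beta:\Phi(H)\to\bigoplus_j\Phi(J_j)$ be induced by the inclusion. The $(j,i)$ entry of $\beta\alpha$ is induced by the bimodule $J_j\otimes^{\mathbf L}_HJ_i$. By Proposition 6.1, $\beta\alpha$ is triangular with identities on the diagonal. Hence $\beta$ is an isomorphism, and Theorem A gives $\Phi(J_d)\cong\Phi(\Pi_d)$.

Algebraic K-theory and Hochschild homology commute with filtered colimits. The statement for $\mathcal H(G)$ therefore follows by summing over $\mathfrak s$. ∎

## 7. Proof of Theorem D

(a) Blanc's invariant commutes with filtered colimits [Bl], so we may fix $\mathfrak s$. Theorem C gives $K_*^{Bl}(H)\cong\bigoplus_dK_*^{Bl}(\Pi_d)$.

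Use the notation of §4. Halpern-Leistner and Pomerleano [HP] proved that, for a smooth quasi-projective variety with an action of a finite group, passing to underlying topological bundles identifies $K^{Bl}$ of the quotient stack with equivariant topological K-theory. Thus
$$K^{Bl}_*([Y/R^+])\cong K^*_{R^+}(Y).$$
Both sides split according to the characters of the central subgroup $\mu_n$, which acts trivially on $Y$. Passing to topological bundles commutes with taking isotypic parts. The summand belonging to $D$ gives
$$K_*^{Bl}(\Pi_d)\cong K^*_{R,\natural}(Y).$$
By Theorem A, restriction to $K^*_{R,\natural}(Y^t)$ is an isomorphism, inverse to pullback along the retraction.

Step 5 of §4 applies equally to continuous sections over $Y^t$. With (4), it shows that $C(X^u,\mathcal E)^\Gamma$ is a full corner of a matrix algebra over $C(Y^t)\rtimes_\natural R$. (This is a variant of the main theorem of [CC].) The Green–Julg theorem and (F5) now give
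$$\bigoplus_dK^*_{R_d,\natural_d}(Y_d^t)\cong K_*(C_r).$$

The algebraic and the continuous Morita equivalences come from the same bundle $\mathcal V$. So the composite of the functors used sends a projective module $P$ to $C_r\otimes_JJ\otimes_HP=C_r\otimes_HP$. Finally, $\mu$ is bijective by [La].

(b) Put $J^\infty=\prod_dC^\infty(X,\mathcal E)^\Gamma$, a Fréchet algebra. By (F5), restriction to $X^u$ defines $\mathrm{res}:J^\infty\to S$.

On each bundle of algebras $\mathcal E$, choose a connection compatible with multiplication and average it over $\Gamma$. For $0\le t\le1$, let $(h_tf)(u\nu)$ be the parallel transport of $f(u\nu^t)$ to $u\nu$ along the ray $s\mapsto u\nu^s$. The group $\Gamma$ permutes these rays, so the $h_t$ form a smooth family of endomorphisms of $J^\infty$.

We have $h_1=\mathrm{id}$ and $h_0=\varrho\circ\mathrm{res}$, where $\varrho:S\to J^\infty$ is pullback along the retraction $u\nu\mapsto u$ followed by parallel transport. Also $\mathrm{res}\circ\varrho=\mathrm{id}$. So $\mathrm{res}$ is a smooth homotopy equivalence, and hence an isomorphism on continuous $HP_*$.

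The map $H\to J$ is an isomorphism on $HP_*$ by Theorem C, and $H\to S$ is one by [So1]. Hence so is $J\to J^\infty$. ∎

## 8. Examples

For $GL_n$ the orbifolds reduce to the varieties of [BP].

**Corollary 8.1.** *Let $G=GL_n(F)$. Then $D^b(\mathrm{Rep}_{fg}(G)^{\mathfrak s})$ has a semiorthogonal decomposition into the categories $D^b\mathrm{Coh}(\mathcal O(\phi))$, where $\mathcal O(\phi)\cong\mathbb A^l\times\mathbb G_m^{k(\phi)}$ runs over the Brodzki–Plymen components in $\mathfrak s$. For every additive invariant, $\Phi(H)\cong\bigoplus_\phi\Phi(\mathcal O(\phi))$. In particular, the algebraic K-groups are*
$$K_i(H)\cong\bigoplus_\phi\ \bigoplus_{j=0}^{k(\phi)}K_{i-j}(\mathbb C)^{\binom{k(\phi)}{j}} .$$

*Proof.* The quotients $X/\Gamma$ are the products of symmetric powers of $\mathbb C^\times$ that [BP] denote by $\mathcal O(\phi)$. It suffices to show that $J_d$ is Morita equivalent to $\mathcal O(X)^\Gamma$ (compare [Su], [Da]).

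For $GL_n$ and its Levi subgroups, representations unitarily induced from discrete series are irreducible and generic. By [JPS], some open subgroup of $K_{\max}$ has a one-dimensional space of fixed vectors in $I_P(\delta)$. Shrink $K$ to lie in this subgroup, and let $e$ be its idempotent.

Then $e$ has rank one in every fibre of $\mathcal E$, so $eJ_de=\mathcal O(X)^\Gamma$. By Lemma 3.2 the simple $J_d$-modules are of the form $I_P(\delta\chi)^K$, and $e$ kills none of them. So $e$ is a full idempotent.

The formula for $K_i$ follows from Quillen's fundamental theorem for regular rings. ∎

Taking $\Phi=HP$ recovers [BP, Theorem 2.1]. In type $A$, the decomposition is closely related to the affine cell filtration of Koenig and Xi [KX].

For the Iwahori block of $SL_2(F)$, the set $\Delta$ consists of the unramified principal series and the Steinberg representation. Theorem B reads
$$D^b(H\text{-mod})=\big\langle D^b\mathrm{Coh}(\mathrm{pt}),\ D^b\mathrm{Coh}[\mathbb A^1/\{\pm1\}]\big\rangle .$$
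The two points over $0\in\mathbb A^1$ are the two summands of the reducible unitary principal series. The decomposition is not orthogonal, because the Steinberg representation embeds in a standard principal series. So "semiorthogonal" in Theorem B cannot be improved to "orthogonal".

## References

[AG] M. Auslander, O. Goldman, *The Brauer group of a commutative ring*, Trans. Amer. Math. Soc. 97 (1960).

[BDD] R. Bezrukavnikov, S. Dawydiak, G. Dobrovolska, *On the structure of the affine asymptotic Hecke algebras*, with an appendix by R. Bezrukavnikov, A. Braverman and D. Kazhdan, Transform. Groups 28 (2023).

[Be] J. Bernstein, *Representations of p-adic groups*, notes by K. Rumelhart, Harvard, 1992.

[BK] A. Braverman, D. Kazhdan, *Remarks on the asymptotic Hecke algebra*, in Lie Groups, Geometry, and Representation Theory, Progr. Math. 326 (2018).

[BL] A. Bartels, W. Lück, *Algebraic K-theory of reductive p-adic groups*, arXiv:2306.03452.

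[Bl] A. Blanc, *Topological K-theory of complex noncommutative spaces*, Compos. Math. 152 (2016).

[Bo] N. Bourbaki, *Groupes et algèbres de Lie*, Chapitres IV–VI.

[BP] J. Brodzki, R. Plymen, *A geometric counterpart of the Baum–Connes map for GL(n)*, arXiv preprint, December 2001.

[CC] P. Clare, T. Crisp, *Reduced C\*-algebras and K-theory for reductive p-adic groups*, arXiv:2603.29965.

[Da] S. Dawydiak, *On Braverman–Kazhdan's asymptotic Hecke algebra for inner forms of GL(n)*, arXiv:2606.21313.

[DN] J.-M. Drezet, M. S. Narasimhan, *Groupe de Picard des variétés de modules de fibrés semi-stables sur les courbes algébriques*, Invent. Math. 97 (1989).

[HP] D. Halpern-Leistner, D. Pomerleano, *Equivariant Hodge theory and noncommutative geometry*, Geom. Topol. 24 (2020).

[JPS] H. Jacquet, I. Piatetski-Shapiro, J. Shalika, *Conducteur des représentations du groupe linéaire*, Math. Ann. 256 (1981).

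[KX] S. Koenig, C. Xi, *Affine cellular algebras*, Adv. Math. 229 (2012).

[La] V. Lafforgue, *K-théorie bivariante pour les algèbres de Banach et conjecture de Baum–Connes*, Invent. Math. 149 (2002).

[Me] R. Meyer, *Homological algebra for Schwartz algebras of reductive p-adic groups*, in Noncommutative Geometry and Number Theory, Vieweg, 2006; arXiv:math/0501548.

[OS1] E. Opdam, M. Solleveld, *Extensions of tempered representations*, Geom. Funct. Anal. 23 (2013).

[OS2] E. Opdam, M. Solleveld, *Resolutions of tempered representations of reductive p-adic groups*, J. Funct. Anal. 265 (2013); arXiv:1203.1237.

[Pl] R. Plymen, *Reduced C\*-algebra for reductive p-adic groups*, J. Funct. Anal. 88 (1990).

[Re] D. Renard, *Représentations des groupes réductifs p-adiques*, Soc. Math. France, 2010.

[Si] A. Silberger, *The Knapp–Stein dimension theorem for p-adic groups*, Proc. Amer. Math. Soc. 68 (1978); correction, 76 (1979).

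[So1] M. Solleveld, *Periodic cyclic homology of reductive p-adic groups*, J. Noncommut. Geom. 3 (2009).

[So2] M. Solleveld, *Endomorphism algebras and Hecke algebras for reductive p-adic groups*, J. Algebra 606 (2022).

[So3] M. Solleveld, *Hochschild homology of reductive p-adic groups*, arXiv:2203.06435.

[So4] M. Solleveld, *Group algebras of reductive p-adic groups, their representations and their noncommutative geometry*, arXiv:2510.17260.

[Su] K. Suzuki, *Trace Paley–Wiener theorem for Braverman–Kazhdan's asymptotic Hecke algebra*, arXiv:2407.02752.

[Ta] G. Tabuada, *Invariants additifs de dg-catégories*, Int. Math. Res. Not. 2005, no. 53.

[Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques (d'après Harish-Chandra)*, J. Inst. Math. Jussieu 2 (2003).
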